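\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm}

\newcommand\fk[1]{{\mathfrak #1}}
\newcommand\C[1]{{\mathcal #1}}
\newcommand\bC{{\mathbb C}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\bR{{\mathbb R}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\al{\alpha}
\newcommand\ep{\varepsilon}
\newcommand\fg{\fk g}
\newcommand\ft{\fk t}
\newcommand\tr{\operatorname{tr}}
\newcommand\ad{\operatorname{ad}}
\newcommand\val{\operatorname{val}}
\newcommand\vol{\operatorname{vol}}
\newcommand\sgn{\mathsf{sgn}}
\newcommand\triv{\mathsf{triv}}
\newcommand\el{\mathsf{ell}}
\newcommand\EF{\mathsf{EF}}
\newcommand\Fl{\mathsf{Fl}}
\newcommand\Gr{\mathsf{Gr}}
\newcommand\Fr{\mathsf{Fr}}
\newcommand\Spr{\mathsf{Spr}}
\newcommand\hh{\mathsf h}
\newcommand\NN{\mathsf N}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
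\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{subsection}

\begin{document}

\title{Affine Springer fibers and the exotic Fourier transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the virtual Weyl group character on the stable part of the cohomology of every elliptic affine Springer fiber of a simply connected semisimple group. The answer is obtained by applying Lusztig's exotic Fourier transform to the values of the Hecke algebra characters on a braid. In particular, the Fourier matrix on elliptic classes, which governs the formal degrees of Iwahori-spherical discrete series, is given by Lefschetz numbers. The proof rests on a reciprocity law between orbital integrals and the number of irregular connections on the projective line.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\begin{small}
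\tableofcontents
\end{small}

\section{Introduction}

\subsection{} In this paper, we prove a closed formula (Theorem \ref{t:main}) for the Weyl group equivariant Euler characteristic of the stable part of an elliptic affine Springer fiber. Let $G$ be a complex, simply connected, semisimple group with Weyl group $W$. Let $\gamma\in\fg((t))$ be any regular semisimple element whose affine Springer fiber $\Fl_\gamma$ is a nonempty projective variety. The component group $A$ of the centralizer of $\gamma$ acts on $H^\bullet(\Fl_\gamma)$. The invariants form the stable part, which is the part that computes stable orbital integrals. As $t$ circles the origin, $\gamma$ traces a braid $\beta_\gamma$. We show that, for all $w\in W$,
\begin{equation}\label{e:intro}
\sum_i(-1)^i\tr(w,H^i(\Fl_\gamma)^A)=\lim_{v\to1}\ \frac1{\det(1-v^2w)}\sum_{\delta,\delta'\in\widehat W}\{\delta,\delta'\}\,\delta_v(\beta_\gamma^{-1})\,\delta'(w).
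\end{equation}
Here $\delta_v$ is a character of the finite Hecke algebra and $\{~,~\}$ is the exotic Fourier transform of \cite{L1}.

Ciubotaru and Opdam \cite{CO} expressed the formal degrees of Iwahori-spherical discrete series through the restriction of $\{~,~\}$ to elliptic conjugacy classes and the function $1/\det(1-qw)$. They asked how their elliptic fake degrees are related to the almost characters of $p$-adic groups, which are defined in \cite{L3} by means of affine Springer fibers. Formula (\ref{e:intro}) gives an answer. Their Fourier matrix is, up to explicit factors, the matrix of Lefschetz numbers of elliptic elements of $W$ on affine Springer fibers. Their formal degrees are weighted sums of the elliptic fake degrees of these fibers (Corollaries \ref{c:ell} and \ref{c:formal}).

The varieties $\Fl_\gamma$ were introduced in \cite{KL}. The appendix to that paper shows that their point counts need not be polynomial in $q$. Their Euler characteristics have been understood in two situations.
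\begin{itemize}
\item For homogeneous $\gamma$, one can use a torus action and Cherednik algebras \cite{Fa,So,VV,OY}.
\item In type $A$, one has Maulik's proof \cite{Mau} of the Oblomkov--Shende conjecture \cite{OS}, and the formulas of Kivinen and Tsai \cite{KT}.
\end{itemize}
We know of no earlier general formula outside these cases. The class function on the right of (\ref{e:intro}) is due to Trinh \cite{T1,T2}. He related it to the varieties of section \ref{s:braidvar} and, for periodic braids, to Cherednik algebras. He also conjectured a relation, in all types, with the cohomology of affine Springer fibers and its perverse filtration. Formula (\ref{e:intro}) establishes the numerical form of this relation, with the filtration forgotten, for all elliptic $\gamma$. We do not prove the graded statement, and we do not treat the nontrivial characters of $A$.

\subsection{} The idea of the proof is to let the integer $N$ in $\Fl_{t^N\gamma}$ become negative. The fiber is then empty, but its point count has a natural continuation in $N$, given by the Shalika germ expansion. We prove that for $N\ll0$ this continuation counts connections on $\mathbb P^1$ with polar part $t^N\gamma$. The Riemann--Hilbert correspondence identifies these connections with chains of flags, and the chains are counted by the exotic Fourier transform. A linear recurrence then leads back to $N=0$.

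For homogeneous $\gamma$, such moduli spaces are compared with $\Fl_\gamma$ in \cite{BBMY} by means of a contracting torus action. Our reciprocity law replaces that action. Its proof uses the contractibility of convex subsets of the building in the manner of \cite{SS,MS,BKV}, together with Arthur's truncation \cite{Ar}. The Poisson summation step is in the spirit of \cite{CV,Gro}. In type $A$, the parallel between dilation of $\gamma$ and the full twist appears in \cite{KT}.

The paper is arranged as follows. Section \ref{s:braids} collects what we need about finite groups of Lie type. The main theorem is stated in section \ref{s:asf}. Section \ref{s:rec} proves the reciprocity law (Theorem \ref{t:rec}), section \ref{s:conn} treats connections, and section \ref{s:proof} completes the proof. The applications, and examples in types $G_2$ and $C_2$, are in section \ref{s:app}.

\section{Braids and the exotic Fourier transform}\label{s:braids}

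\subsection{} Let $G$ be a simply connected semisimple Chevalley group of rank $l$, with Lie algebra $\fg$, split maximal torus $H$, root system $\Phi$ and Weyl group $W$. Write $\al_i$ for the simple roots, $\omega_i$ for the fundamental weights, and $\nu$ for the number of positive roots. The adjoint action is written $g\cdot X$. Determinants of elements of $W$ are taken in the reflection representation $E$. Set
$$\ep(w)=(-1)^l\sgn(w),\quad\text{so that}\quad\det(q-w)=\ep(w)\det(1-qw).$$

The ground field is either $\bC$ or a finite field $k$ with $q$ elements. In the second case, the characteristic is always larger than a constant that depends only on $\Phi$. In particular, the Killing form is nondegenerate, and $\exp$ identifies the nilpotent cone $\C N$ with the unipotent variety $\C U$. We fix an isomorphism $\overline\bQ_\ell\cong\bC$.

\subsection{} Let $\sigma_w$ be the positive lift of $w\in W$ to the braid group, and let $\Delta^2=\sigma_{w_0}^2$ be the full twist. Let $\C H$ be the Hecke algebra of $W$ over $\bQ(v)$, with relations $(T_s-q)(T_s+1)=0$, $q=v^2$. The image of a braid $\beta$ in $\C H$ is denoted by $T_\beta$. Each $\delta\in\widehat W$ deforms to a character $\delta_v$ of $\C H$, and we write $\delta_v(\beta)=\delta_v(T_\beta)$. This Laurent polynomial does not change if $\beta$ is conjugated or read backwards. Moreover \cite[Chapter 9]{GP},
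\begin{equation}\label{e:twist}
\delta_v(\Delta^2\beta)=q^{m_\delta}\delta_v(\beta),\qquad m_\delta=\sum_{r\text{ reflection}}\Big(1+\frac{\delta(r)}{\delta(1)}\Big)\in\{0,1,\dots,2\nu\}.
\end{equation}

Let $\rho_\delta$ be the unipotent principal series character of $G(k)$ attached to $\delta$. Let $R_w=\sum_{\delta'}\delta'(w)R_{\delta'}$ be the Deligne--Lusztig character, expanded in almost characters. By \cite[Theorem 4.23]{L1}, the number
$$\{\delta,\delta'\}=\langle\rho_\delta,R_{\delta'}\rangle$$
is an entry of the exotic Fourier matrix. It is symmetric and independent of $q$.

\begin{definition}[cf. \cite{T2}]
For a braid $\beta$ and $w\in W$, set
$$\hh_\beta(w)=\frac1{\det(1-qw)}\sum_{\delta,\delta'\in\widehat W}\{\delta,\delta'\}\,\delta_v(\beta)\,\delta'(w)\in\bQ(v).$$
\end{definition}

\subsection{} Let $\Spr$ be the Springer complex on $[\C N/G]$. Its stalks are the cohomology groups of Springer fibers, and we normalize the action of $W$ to be trivial on $H^0$. The Green function $Q_w$ on $\fg(k)$ is the trace of $\Fr\circ w$ on $\Spr$, extended by zero.

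Fix a nontrivial character $\psi$ of $k$, and put $\hat\varphi(X)=\sum_Z\varphi(Z)\psi(\langle X,Z\rangle)$ for functions on $\fg(k)$. For a Levi subgroup $M$, Harish-Chandra restriction ${}^*\!R_M$ of invariant functions is the average over the nilradical of a parabolic subalgebra. It does not depend on the choice of parabolic. Its adjoint for the pairings $\langle\varphi,\varphi'\rangle_M=|M(k)|^{-1}\sum\varphi\varphi'$ is $R_M$. We use the following standard identities \cite{Sp,Ka,DL,Le}:
\begin{align}
&\hat Q_w=\sgn(w)q^\nu Q_w\quad\text{on }\C N(k),\label{e:Q1}\\
&\textstyle\sum_{M\text{ standard}}(-1)^{\dim Z(M)}R_M{}^*\!R_MQ_w=\ep(w)Q_w,\label{e:Q2}\\
&\textstyle|G(k)|^{-1}\sum_{u\in\C U(k)}\rho_\delta(u)Q_w(\log u)=\langle\rho_\delta,R_w\rangle/\det(q-w).\label{e:Q3}
\end{align}

\subsection{}\label{s:spread} Let $\C M$ be a finite union of quotient stacks of finite type, with finite stabilizers and with a map to $[\C N/G]$. Over $\bC$ and over $k$, respectively, set
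$$\chi_w(\C M)=\sum_i(-1)^i\tr(w,H^i_c(\C M,\Spr)),\qquad\#_w\C M(k)=\sum_{z\in\C M(k)/\cong}\frac{Q_w(z)}{|\operatorname{Aut}z|}.$$
The invariant $\chi_w$ is additive and satisfies Fubini's theorem for constructible maps.

Call a function of $j\ge1$ an \emph{exponential sum} if it has the form $\sum_ic_i\lambda_i^j$, with finitely many $\lambda_i\in\bC^\times$. These functions form the group ring of $\bC^\times$, and the \emph{value at $0$}, namely $\sum c_i$, is a ring homomorphism. Spread a complex stack $\C M$ out over a finitely generated ring, and reduce it at a general closed point with residue field $k$. Let $k_j$ be the extension of $k$ of degree $j$. By the trace formula \cite{Be} and generic base change, $\#_w\C M(k_j)$ is an exponential sum whose value at $0$ is $\chi_w(\C M)$.

\subsection{}\label{s:braidvar} For a positive braid $b=\sigma_{w_1}\cdots\sigma_{w_m}$, let $\C U(b)$ be the variety of tuples $(u,B_0,\dots,B_m)$ such that $u\in\C U$, the Borel subgroups $B_{j-1},B_j$ are in relative position $w_j$, and $B_m=uB_0u^{-1}$. It maps to $\C N$ by $\log u$.

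\begin{lemma}[cf. \cite{T2}]\label{l:betti}
Suppose that $G$ acts on the complex variety $\C U(b)$ with finite stabilizers. Then $\hh_b(w)$ is a Laurent polynomial in $v$, and
$$\chi_w([\C U(b)/G])=\ep(w)\,\hh_b(w)|_{v=1}.$$
\end{lemma}

\begin{proof}
Over $k$, the number of tuples with a given $u$ is the trace of $uT_b$ on the space of functions on the flag variety. This equals $\sum_\delta\rho_\delta(u)\delta_v(b)$. By (\ref{e:Q3}), $\#_w[\C U(b)/G](k_j)$ is therefore the value of $\ep(w)\hh_b(w)$ at $v=q^{j/2}$. It is also an exponential sum. The ring of exponential sums is free over its subring generated by $q^{\pm j/2}$. Hence the denominator of $\hh_b(w)$ divides its numerator in $\bC[v^{\pm1}]$. Now take the value at $0$.
\end{proof}

\section{Elliptic affine Springer fibers}\label{s:asf}

\subsection{} Let $F$ be the field of Laurent series in $t$ over the ground field, and $\C O$ its ring of integers. Let $\C X$ be the building of $G(F)$, and $\C A=X_*(H)\otimes\bR$ the standard apartment. For $x\in\C A$, assign to $t^j\fg_\al$ the degree $\al(x)+j$, for $\al\in\Phi\cup\{0\}$. This defines the Moy--Prasad lattices $\fg_{x,r}\supset\fg_{x,r+}$, and the definition extends to all $x\in\C X$ by conjugation. The stabilizer $G_x$ is a parahoric subgroup, with filtration $G_{x,r}$.

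The \emph{depth} of $X\in\fg(F)$ is the least valuation of an eigenvalue of $\ad X$. We call $X$ \emph{elliptic} if it is regular semisimple with anisotropic centralizer. The set
$$\C X(X,r)=\{y\in\C X:\ X\in\fg_{y,r}\}$$
is closed and convex. It is nonempty exactly when $X$ has depth $\ge r$, and it is bounded when $X$ is elliptic \cite{AD,KL}.

\subsection{}\label{s:gamma} Now take $F=\bC((t))$, and let $\gamma$ be elliptic of depth $\ge0$. With $I$ an Iwahori subgroup, the affine Springer fibers
$$\Fl_\gamma=\{gI:\ g^{-1}\cdot\gamma\in\operatorname{Lie}I\},\qquad\Gr_\gamma=\{gG(\C O):\ g^{-1}\cdot\gamma\in\fg(\C O)\}$$
are projective varieties \cite{KL}.

The centralizer $G_\gamma$ is classified by an elliptic conjugacy class in $W$, the \emph{type} $w_\gamma$ of $\gamma$. We use the following model. For $x\in\C A$ rational, conjugation by $t^x$ identifies $\fg(F)$ with the loop algebra twisted by $\sigma=\exp(2\pi ix)$. It carries the degree to the exponent of $t$. Choose $x$ so that $\sigma$ normalizes a maximal torus $H'$ and acts on it by $w_\gamma$. After conjugation, $\gamma$ is a twisted loop in $\operatorname{Lie}H'$ \cite[\S1]{KL}. The centralizer $\ft$ of $\gamma$ and its orthogonal complement $\ft^\perp$ are then graded, and $\ft$ has no component of degree $0$. In particular, $\gamma$ has positive depth. We have
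$$G_\gamma\subset A\,G_{x,0+},\qquad A:=(H')^\sigma\cong\pi_0(G_\gamma).$$

Reduction of $g^{-1}\cdot\gamma$ modulo $t$ gives a map $\Gr_\gamma\to[\C N/G]$, and $H^\bullet(\Fl_\gamma)=H^\bullet(\Gr_\gamma,\Spr)$. Thus $W\times A$ acts on $H^\bullet(\Fl_\gamma)$, as in \cite{L2}. Set
$$\chi_\gamma(w)=\sum_i(-1)^i\tr(w,H^i(\Fl_\gamma)^A).$$

Truncate $\gamma$ at a high order, and let $t$ run counterclockwise around a small circle. The image of $\gamma(t)$ in $\fk h^{\mathrm{reg}}/W$ is a loop, which defines a conjugacy class $\beta_\gamma$ in the braid group. Its image in $W$ is $w_\gamma$, and $\beta_{t\gamma}=\Delta^2\beta_\gamma$.

\begin{theorem}\label{t:main}
Let $\gamma\in\fg(\bC((t)))$ be elliptic of depth $\ge0$. For every $w\in W$, the function $\hh_{\beta_\gamma^{-1}}(w)$ is a Laurent polynomial in $v$, and
$$\chi_\gamma(w)=\hh_{\beta_\gamma^{-1}}(w)\big|_{v=1}.$$
\end{theorem}

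Since $\delta_v(\beta^{-1})=\delta_{v^{-1}}(\beta)$, an equivalent form is
\begin{equation}\label{e:positive}
\chi_\gamma(w)=\lim_{v\to1}\frac1{\det(q-w)}\sum_{\delta,\delta'}\{\delta,\delta'\}\,\delta_v(\beta_\gamma)\,\delta'(w).
\end{equation}

\subsection{} We shall replace $\gamma$ by a neighbourhood of it. Let $\varrho=\max_\al\val\al(\gamma)$, where $\al$ runs over the roots of $H'$.

\begin{lemma}\label{l:nbhd}
The following statements hold for every sufficiently large integer $n$.
\begin{enumerate}
\item If $\gamma'\in\gamma+\ft_{\ge n}$ and $n'\ge n$, then every element of $\gamma'+\fg_{x,n'}$ is $G_{x,0+}$-conjugate to an element of $\gamma'+\ft_{\ge n'}$.
\item If $\gamma',\gamma''\in\gamma+\ft_{\ge n}$ and $g\cdot\gamma'=\gamma''$, then $\gamma'=\gamma''$ and $g\in G_\gamma$.
\item All $\gamma'\in\gamma+\fg_{x,n}$ have the same fiber $\Gr_{\gamma'}$ and the same map to $[\C N/G]$.
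\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $n>2\varrho$. An error term in $\ft^\perp_{\ge m}$, with $m\ge n'$, has the form $[U,\gamma']$ with $U\in\ft^\perp_{\ge m-\varrho}$. Conjugating by an element of $G_{x,m-\varrho}$ that corresponds to $U$ removes this term and introduces only terms of degree $>m$. Now iterate.

(2) The element $g$ normalizes $\ft$ and acts on it by an element of the Weyl group. For $n$ large, no nontrivial element of the Weyl group fixes $\gamma$ modulo $\ft_{\ge n}$.

(3) Choose an open ball around $x$ that contains $\C X(\gamma,0)$. Take $n$ so large that $\fg_{x,n}\subset\fg_{y,0+}$ for all $y$ in the closed ball. Then $\C X(\gamma',0)$ and $\C X(\gamma,0)$ agree on the closed ball, and hence everywhere by convexity. At each of their points $y$, we have $\gamma'\equiv\gamma$ modulo $\fg_{y,0+}$.
\end{proof}

Fix an even integer $n$ as in the lemma. By (3), we may assume that $\gamma$ is a polynomial in $t$. Set
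$$S=G_x\cdot(\gamma+\fg_{x,n}).$$
Modulo $\fg_{x,n}$, this is an orbit of an algebraic group. By (1) and (2), the stabilizer of the coset $\gamma+\fg_{x,n}$ is the semidirect product of $A$ with a connected pro-unipotent group.

\subsection{}\label{s:local} Spread these data out and reduce them at a general closed point, with finite residue field $k$. We may assume that $A$ is constant. Lemma \ref{l:nbhd} and the description of the stabilizer remain valid; for (3), note that the disjointness of $\C X(\gamma,0)$ from a sphere is a condition of finite type.

Now let $F=k((t))$. Give $\fg(F)$ the Haar measure for which $t\fg(\C O)$ has volume $1$. Let $\tilde Q_w$ be the inflation of $Q_w$ to $\fg(\C O)$, extended by zero. Consider the invariant measure
$$\mu_0=\sum_{g\in G(F)/G_x}1_{g\cdot S(k)}\,dX.$$

\begin{lemma}\label{l:local}
There is an integer $c$, unchanged when $k$ is extended, such that
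$$\mu_0(\tilde Q_w)=q^c\,|G(k)|\sum_i(-1)^i\tr(\Fr\circ w,H^i(\Fl_\gamma)^A).$$
\end{lemma}

\begin{proof}
Interchanging the roles of $G_x$ and $G(\C O)$, we get
$$\mu_0(\tilde Q_w)=\frac{\vol G(\C O)}{\vol G_x}\int_{S(k)}\ \sum_{g\in G(F)/G(\C O)}\tilde Q_w(g^{-1}\cdot X)\,dX.$$
The inner sum is the trace of $\Fr\circ w$ on $H^\bullet(\Fl_X)$, and by Lemma \ref{l:nbhd}(3) it depends only on $X$ modulo $\fg_{x,n}$. By Lang's theorem, the $G_x$-orbits on $S(k)/\fg_{x,n}$ are indexed by $a\in A$. The stabilizer of each has volume $|A|$ times a fixed power of $q$, if we give $G_{0,0+}$ volume $1$. On the orbit indexed by $a$, the inner sum is the trace of $a\,\Fr\circ w$ on $H^\bullet(\Fl_\gamma)$. Summing over $a$ gives the result.
\end{proof}

\section{A reciprocity law for orbital integrals}\label{s:rec}

\subsection{} In this section $F=k((t))$, and $\langle X,Z\rangle$ is the constant term of the Killing form. Fourier transforms on $\fg(F)$ are taken with the kernel $\psi(\langle X,Z\rangle)$. The dual of $\fg_{y,r}$ is $\fg_{y,(-r)+}$.

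Let $\C J$ be the span of the nilpotent orbital integrals $\mu_O$. They are Radon measures \cite{Mc}, and
\begin{equation}\label{e:hom}
\mu_O(h(t^{-2}\,\cdot))=q^{-\dim O}\mu_O(h).
\end{equation}
We use the homogeneity theorem of DeBacker \cite[Theorem 2.1.5]{D1} in the following form.

\begin{theorem}\label{t:DB}
Let $\mu$ be an invariant distribution supported on elements of depth $>r$. There is a unique $D_\mu\in\C J$ which agrees with $\mu$ on $\sum_yC_c(\fg(F)/\fg_{y,r+})$.
\end{theorem}

By uniqueness, $D_\mu$ does not depend on $r$, and its formation commutes with dilations. Notice that $\mu(h)=D_\mu(h)$ whenever $\hat h$ is supported on elements of depth $\ge-r$. If $\mu$ is supported in positive depth, then $D_\mu(\tilde Q_w)=\mu(\tilde Q_w)$.

\subsection{} Set $\Gamma=G(k[t^{-1}])$ and $\Lambda=\fg(k[t^{-1}])$. The lattice $\Lambda$ has covolume $1$, and its dual is $t^{-1}\Lambda$. Write $Y(\infty)$ for the constant term of $Y\in\Lambda$. Poisson summation gives, for a test function $h$ and a function $\varphi$ on $\fg(k)$,
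\begin{equation}\label{e:poisson}
\sum_{Z\in\Lambda}\varphi(Z(\infty))\,\hat h(Z)=\sum_{Y\in\Lambda}\hat\varphi(Y(\infty))\,h(Y).
\end{equation}

By Soul\'e's theorem \cite{Sou}, the closed dominant cone $\C C\subset\C A$ is a strict fundamental domain for $\Gamma$ on $\C X$. For $y\in\C C$, let $P=MN$ be the standard parabolic subgroup for which the roots of $M$ are those vanishing at $y$. The stabilizer $\Gamma_y$ is the semidirect product of $M(k)$ with a subgroup of $N(F)$ of order $|\Lambda\cap\fg_{y,0}\cap\fk n(F)|$. We also note that, for $r\ge0$ and $y\in\C C$,
\begin{equation}\label{e:cusp}
\al_i(y)>r\quad\Longrightarrow\quad\Lambda\cap\fg_{y,-r}\subset\fk p_i(F),
\end{equation}
where $P_i$ is the maximal parabolic subgroup attached to $\al_i$.

Let $x\in\C A$, and let $f$ be a $G_x$-invariant test function such that
\begin{equation}\label{e:f}
f\text{ is supported on elliptic elements and is invariant under translation by }\fg_{x,0}.
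\end{equation}
The function $m(X)=\sum_{g\in G(F)/G_x}f(g^{-1}\cdot X)$ is locally constant. Put $\mu=m\,dX$. Since $\hat f$ is supported in $\fg_{x,0+}$, the distribution $\hat\mu$ is supported in positive depth. For an invariant function $\varphi$ on $\fg(k)$, set
\begin{equation}\label{e:N}
\begin{aligned}
\NN(f,\varphi)&=\sum_{Y\in\Gamma\backslash\Lambda}\frac{m(Y)\varphi(Y(\infty))}{|\Gamma_Y|}\\
&=\sum_{g\in\Gamma\backslash G(F)/G_x}\frac1{|\Gamma_{gx}|}\sum_{Y\in\Lambda}f(g^{-1}\cdot Y)\varphi(Y(\infty)).
\end{aligned}
\end{equation}
The sums are finite by (\ref{e:cusp}). They count Higgs bundles on $\mathbb P^1$ with prescribed polar part at $0$.

\begin{theorem}\label{t:rec}
For $f$ as in (\ref{e:f}) and $w\in W$,
$$\NN(f,Q_w)=\frac{\ep(w)}{q^l\,|G(k)|}\,D_\mu(\tilde Q_w).$$
\end{theorem}

The proof occupies the rest of this section. We join the two sides by a family of Euler characteristics that depends on two real parameters.

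\subsection{} Write $\int d\chi$ for integration against the additive Euler characteristic, for which an open $d$-cell has mass $(-1)^d$. A compact convex semialgebraic subset of $\C X$ has mass $1$ if it is nonempty, since it is contractible.

Let $\mu$ be any invariant Radon measure on $\fg(F)$. For $e,s\ge0$, define a $\Gamma$-invariant function on $\C X$ by
$$\Theta_{e,s}(y)=\sum_{Z\in\Lambda\cap\fg_{y,-s}}Q_w(Z(\infty))\int_{\fg_{y,-e}}\psi(\langle X,Z\rangle)\,d\mu(X).$$
Fix $\xi$ in the interior of $\C C$. Put $\Omega=\{y\in\C C:\ \omega_i(y)<\omega_i(\xi)\text{ for all }i\}$ and
$$I_\mu(e,s)=\int_\Omega\frac{\Theta_{e,s}(y)}{|\Gamma_y|}\,d\chi(y).$$
We only consider parameters with $e+s<\min_i\al_i(\xi)$. The integrand is constant on the cells of a locally finite hyperplane arrangement in the variables $(y,e,s)$.

We need two preliminary facts. The first concerns a linear combination $\phi_\tau(y)$ of characteristic functions of compact convex polytopes in $\C A\times[0,1]$. Let $B(y,\eta)$ denote a closed ball. Then, for small $\tau>0$,
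\begin{equation}\label{e:nearby}
\int\phi_\tau\,d\chi=\int\phi^+d\chi,\qquad\text{where }\ \phi^+(y)=\int_{B(y,\eta)}\phi_\tau\,d\chi\quad(0<\tau\ll\eta\ll1).
\end{equation}
It suffices to check this for one polytope. If the polytope has points with $\tau>0$, then $\phi^+=\phi_0$, and otherwise both sides vanish.

For the second fact, we identify $\fg_{y,r}/\fg_{y,r+}$, for $y\in\C A$, with a subspace of $\fg(k)$ by setting $t=1$. A coset that contains an element of depth $>r$ is then nilpotent.

\begin{lemma}\label{l:pair}
Let $M\supset H$ be a Levi subgroup and $y\in\C A$. Let $\bar X\in\fk m_{y,r}/\fk m_{y,r+}$ and $\bar Z\in\fk m_{y,r'}/\fk m_{y,r'+}$ be commuting nilpotent elements. Then the reductive quotient $\mathsf M_y$ has a cocharacter over $k$ for which $\bar X$ and $\bar Z$ have only positive weights.
\end{lemma}

\begin{proof}
Work over $\bar k$, and let $(X',Z')$ lie in the closed orbit contained in the closure of the orbit of $(\bar X,\bar Z)$. It is again a commuting nilpotent pair. By the graded Jacobson--Morozov theorem \cite[\S4.2 and Appendix A]{D2}, there is a cocharacter of $\mathsf M_y$ for which $X'$ has weight $2$ and the centralizer of $X'$ has nonnegative weights. It contracts $(X',Z')$ to a pair $(0,Z'')$ in the same orbit, so $X'=0$. Likewise $Z'=0$. Thus $(\bar X,\bar Z)$ is unstable, and Kempf's theorem \cite{Ke} provides the cocharacter over $k$.
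\end{proof}

\subsection{} The next proposition is the main step.

\begin{proposition}\label{p:wall}
Let $(e,s)$ be close to $(e_0,s_0)$. Then $I_\mu(e,s)=I_\mu(e_0,s_0)$ in each of the following cases.
\begin{enumerate}
\item $e\ge e_0$ and $s\ge s_0$.
\item $e_0+s_0>0$, the measure $\mu$ is supported in depth $>-e_0$, and either $s_0=0$ or $\hat\mu$ is supported in positive depth.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply (\ref{e:nearby}) to the integrand, extended by zero outside $\Omega$, along a segment starting at $(e_0,s_0)$. It suffices to prove that $\phi^+(y)=\phi_0(y)$ for every $y$ in the closure of $\Omega$. Fix such a $y$. Let $\mathbb B\subset\C X$ be a small closed ball around $y$, and take $(e,s)$ much closer to $(e_0,s_0)$ than the radius of $\mathbb B$.

For $Z\in\Lambda\cap\fg_{y,-s_0}$ and a coset $\bar X\in\fg_{y,-e_0}/\fg_{y,(-e_0)+}$, put
\begin{align*}
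c(Z,\bar X)&=Q_w(Z(\infty))\int_{\bar X}\psi(\langle X,Z\rangle)\,d\mu(X),\\
K(Z,\bar X)&=\{z\in\mathbb B:\ \bar X\subset\fg_{z,-e},\ Z\in\fg_{z,-s}\}.
\end{align*}
The set $K(Z,\bar X)$ is compact and convex. It depends on $Z$ only through its class $\bar Z$ modulo $\fg_{y,(-s_0)+}$. On $\mathbb B$ we have $\Theta_{e,s}=\sum c(Z,\bar X)1_{K(Z,\bar X)}$, and $\Theta_{e_0,s_0}(y)=\sum c(Z,\bar X)$.

Let $J=\{i:\ \omega_i(y)=\omega_i(\xi)\}$, so that $J$ is empty exactly when $y\in\Omega$. The difference $\xi-y$ is a positive combination of the coroots $\al_j^\vee$ with $j\notin J$. Hence
$$\al_i(y)\ge\al_i(\xi)>e_0+s_0\qquad\text{for }i\in J.$$
Let $P=MN=\bigcap_{i\in J}P_i$. For $i\in J$, let $b_i$ be the extension of $\omega_i$ to $\C X$ that is invariant under the bounded subgroups of $P_i(F)$. It is a negative multiple of a Busemann function, so it is concave. It is invariant under $\Gamma_y\subset P_i(F)$. Therefore $\mathbb B\cap\Gamma\Omega$ is defined in $\mathbb B$ by the inequalities $b_i<\omega_i(\xi)$, $i\in J$. Since $\mathbb B\cap\C C$ is a strict fundamental domain for $\Gamma_y$ on $\mathbb B$, inclusion--exclusion gives
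\begin{equation}\label{e:plus}
\phi^+(y)=\frac1{|\Gamma_y|}\sum_{Z,\bar X}c(Z,\bar X)\sum_{J'\subset J}(-1)^{|J'|}\chi(K_{J'}(Z,\bar X)),
\end{equation}
where $K_{J'}=\{z\in K:\ b_i(z)\ge\omega_i(\xi)\text{ for }i\in J'\}$. Each $K_{J'}$ is compact and convex, and contains $K_J$. If $K_J$ is nonempty, the inner sum in (\ref{e:plus}) is $1$ for $J=\emptyset$ and $0$ otherwise. So it suffices to show that $K_J\ne\emptyset$ for all terms that contribute.

In case (1), the point $y$ itself lies in $K_J$. In case (2), we make three observations about a term with $c(Z,\bar X)\ne0$.

\smallskip
(a) \emph{$\bar X$ and $\bar Z$ are nilpotent.} The coset $\bar X$ meets the support of $\mu$, so it is nilpotent. If $s_0=0$, the invariant polynomials of $Z$ lie in $k[t^{-1}]\cap\C O=k$. They therefore equal those of $Z(\infty)\in\C N$, and $Z$ is nilpotent. Otherwise, the Fourier transform of $1_{\bar X}\psi(\langle\cdot,Z\rangle)$ is supported in $-Z+\fg_{y,e_0}$. So $Z+\fg_{y,e_0}$, which is contained in $\bar Z$, has an element of positive depth.

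(b) \emph{$\bar X$ and $\bar Z$ commute.} The group $G_{y,e_0+s_0}$ preserves $\mu$ and the coset $\bar X$. An element of it with class $\bar U$ multiplies $\psi(\langle X,Z\rangle)$ by the constant $\psi(\langle\bar U,[\bar X,\bar Z]\rangle)$. The integral would vanish if this character of $\bar U$ were nontrivial.

(c) \emph{We may assume that $\bar X,\bar Z\in\fk p$.} For $\bar Z$, this follows from (\ref{e:cusp}). Let $L$ be the component of degree $e_0$ of $\fk n(F)$. All roots of $N$ satisfy $\al(y)>e_0$, so $L\subset t^{-1}\Lambda$. Translating $Z$ by $Z'\in L$ changes neither $Z(\infty)$ nor $\bar Z$, and it multiplies $c(Z,\bar X)$ by $\psi(\langle\bar X,Z'\rangle)$. The terms with $\bar X\notin\fk p$ therefore cancel, both in (\ref{e:plus}) and in $\Theta_{e_0,s_0}(y)$.

\smallskip
Apply Lemma \ref{l:pair} to the $\fk m$-components of $\bar X$ and $\bar Z$. Add to the resulting cocharacter a large multiple of $\sum_{i\in J}\omega_i^\vee$, which is central in $M$. For the new cocharacter, all weights of $\bar X$ and $\bar Z$ are positive. It defines a direction at $y$, in an apartment of $M$, along which every $b_i$ with $i\in J$ increases. Let $z$ be the point of the boundary of $\mathbb B$ in this direction. Then $\bar X\subset\fg_{z,(-e_0)+}$ and $Z\in\fg_{z,(-s_0)+}$. Hence $z\in K_J$ when $(e,s)$ is close enough to $(e_0,s_0)$.
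\end{proof}

\subsection{} We now evaluate $I_\mu$ at the two ends of the family.

\begin{lemma}\label{l:zero}
For $D\in\C J$, we have $I_D(0,0)=(-1)^lq^\nu|G(k)|^{-1}D(\tilde Q_w)$.
\end{lemma}

\begin{proof}
Put $\theta_y(Z)=\int_{\fg_{y,0}}\psi(\langle X,Z\rangle)\,dD(X)$. This is an invariant function on $\fg_{y,0}/\fg_{y,0+}$. If $y'$ is close to $y$, then $\theta_{y'}$ is a Harish-Chandra restriction of $\theta_y$.

Let $y\in\C C$, with associated parabolic subgroup $MN$. Every $Z\in\Lambda\cap\fg_{y,0}$ is uniquely of the form $Z_M+Z_0+Z_1$, with $Z_M\in\fk m(k)$, $Z_0\in\fk n(k)$ and $Z_1\in t^{-1}\Lambda\cap\fg_{y,0}$. We have $Z(\infty)=Z_M+Z_0$, while $\theta_y(Z)=\theta_y(Z_M+Z_1)$. Averaging separately over $Z_0$ and $Z_1$, we find
$$\Theta_{0,0}(y)/|\Gamma_y|=\langle{}^*\!R_MQ_w,\theta_{y'}\rangle_M,\qquad y'=(1+\tau)y,\quad0<\tau\ll1.$$
At all but a discrete set of points of the ray through $y$, the reductive quotient is $M$. At each remaining point, the functions $\theta$ on the two sides are restrictions of the same function along opposite parabolic subgroups, so they agree. Therefore $\theta_{y'}={}^*\!R_M\theta_0$.

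The integrand is thus constant on each open face of $\C C$. Such a face meets $\Omega$ in an open cell of dimension $\dim Z(M)$. By (\ref{e:Q2}),
$$I_D(0,0)=\ep(w)\langle Q_w,\theta_0\rangle_G=\frac{\ep(w)}{|G(k)|}\int_{\fg(\C O)}\hat Q_w(X\bmod t)\,dD(X).$$
Since $D$ has nilpotent support, (\ref{e:Q1}) finishes the proof.
\end{proof}

\begin{lemma}\label{l:infty}
Let $\mu=m\,dX$ be attached to $f$ as in (\ref{e:f}), and suppose that it is supported in depth $>-e$. For $s$ large, in a way that does not depend on $\xi$, we have
$$I_\mu(e,s)=\sgn(w)q^{\nu+l}\,\NN(f,Q_w).$$
\end{lemma}

\begin{proof}
For $s$ large, the function $h=m1_{\fg_{y,-e}}$ is invariant under $\fg_{y,s+}$ for all $y\in\C X$. Indeed, it suffices to consider $y$ in a closed alcove. Then $\hat h$ is supported in $\fg_{y,-s}$, and (\ref{e:poisson}) gives
$$\Theta_{e,s}(y)=\sum_{Y\in\Lambda\cap\fg_{y,-e}}m(Y)\,\hat Q_w(Y(\infty)).$$
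By (\ref{e:cusp}), this vanishes at $y\in\C C$ unless $\al_i(y)\le e$ for all $i$, and such points lie in $\Omega$. We may therefore integrate over all of $\Gamma\backslash\C X$. Each $\C X(Y,-e)$ is compact, convex and nonempty, so the result is $\NN(f,\hat Q_w)$.

Now apply (\ref{e:poisson}) to the inner sums in (\ref{e:N}). An element of $\Lambda$ of positive depth is nilpotent, because its invariant polynomials lie in $k[t^{-1}]\cap t\C O=0$. Hence $\NN(f,\hat\varphi)$ depends only on the restriction of $\varphi$ to $\C N(k)$. By (\ref{e:Q1}), we may replace $\varphi=Q_w$ by $\sgn(w)q^{-\nu}\hat Q_w$. The Fourier transform of the latter is $\sgn(w)q^{\nu+l}Q_w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rec}]
Choose $R>0$ such that $\mu$ is supported in depth $>-R$, and put $D=D_\mu$. Take $e\ge R\dim\fg$, then $s$ as in Lemma \ref{l:infty}, and then $\xi$ with all $\al_i(\xi)>e+s$.

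The function $\Theta_{e,0}$ only involves the integrals of the test functions $1_{\fg_{y,-e}}\psi(\langle\cdot,Z\rangle)$, with $Z\in\fg_{y,0}$ nilpotent. The Fourier transform of such a function is supported in $-Z+\fg_{y,e+}$. On this set, the non-leading coefficients of the characteristic polynomial of $\ad X$ have valuation $>e$. So its elements have depth $>e/\dim\fg\ge R$. By Theorem \ref{t:DB}, $I_\mu(e,0)=I_D(e,0)$.

Proposition \ref{p:wall} shows that $I_D$ is constant on the segment from $(0,0)$ to $(e,0)$. It also shows that $I_\mu$ is constant on the segment from $(e,0)$ to $(e,s)$. Hence $I_D(0,0)=I_\mu(e,s)$, and we conclude by Lemmas \ref{l:zero} and \ref{l:infty}.
\end{proof}

\section{Connections on the projective line}\label{s:conn}

\subsection{} We return to the ground field $\bC$ and to the notation $\gamma,x,n,S$ of section \ref{s:asf}. Define $\Gamma$ and $\Lambda$ as before, with $\bC$ in place of $k$. To $Y\in\fg(F)$ we attach the connection $d-Y\,dt/t$. The gauge action is
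$$g*Y=g\cdot Y+t\frac{dg}{dt}g^{-1}.$$
For $y\in\C A$ and $g\in G_y$, the second term lies in $\fg_{y,0}$. It also lies in $\fg_{y,0}$ when $g$ is a standard representative $\dot a$ of an element $a$ of the affine Weyl group.

Let $N\ge n$. The set $S_N=t^{-N}S$ is stable under $G_x$ and under translation by $\fg_{x,0}$. The double cosets $\Gamma\backslash G(F)/G_x$ are indexed by the points $y=ax$ that lie in $\C C$. For each of them, set
$$V_{N,y}=\{Y\in\Lambda\cap\dot a\cdot S_N:\ Y(\infty)\in\C N\}.$$
By (\ref{e:cusp}), this variety is empty for almost all $y$. Since $\dot a*S_N=\dot a\cdot S_N$, the connected group $\Gamma_y$ acts on $V_{N,y}$ by gauge transformations. Put
$$\C M_N=\bigsqcup_y\,[V_{N,y}/\Gamma_y].$$
It maps to $[\C N/G]$ by $Y\mapsto Y(\infty)$.

\begin{proposition}\label{p:conn}
The stack $\C M_N$ has finite stabilizers. The function $\hh_{\Delta^{2N}\beta_\gamma^{-1}}(w)$ is a Laurent polynomial, and
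$$\chi_w(\C M_N)=\ep(w)\,\hh_{\Delta^{2N}\beta_\gamma^{-1}}(w)\big|_{v=1}.$$
\end{proposition}

The proof is given in the next three subsections.

\subsection{} By Lemma \ref{l:nbhd}, $S_N$ is the disjoint union of the sets
$$S(\gamma')=G_x\cdot(\gamma'+\fg_{x,0}),$$
where $\gamma'$ runs over the affine space $t^{-N}(\gamma+\ft_{\ge n})/\ft_{\ge0}$. By Fubini's theorem, it suffices to prove the proposition for the substack $\C M(\gamma')$ of $\C M_N$ defined by one set $S(\gamma')$.

View $\gamma'$ as a twisted loop in $\operatorname{Lie}H'$ with only negative powers of $t$. All $\al(\gamma')$ have negative valuation. Let $\nabla_{\gamma'}$ be the formal connection on $\operatorname{Spec}F$ that becomes $d-\gamma'\,dt/t$ after the gauge transformation $t^x$.

The iteration in Lemma \ref{l:nbhd}(1) also works for the gauge action, because the derivative term has higher degree than the term being removed. The remainder lies in $\ft_{\ge0}=\ft_{>0}$, and it is removed by $\exp(\ft_{>0})$. Thus $S(\gamma')$ is a single gauge orbit of $G_x$, that of $\nabla_{\gamma'}$. Since $\gamma'$ is regular, the automorphism group of $\nabla_{\gamma'}$ is $(H')^\sigma=A\subset G_x$.

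Let $\Gamma_1$ be the kernel of evaluation at $\infty$ in $\Gamma$. Consider the algebraic stack
$$\widetilde{\C M}=\Gamma_1\backslash\{(gG_x,Y):\ Y\in\Lambda\cap g*S(\gamma'),\ Y(\infty)\in\C N\}.$$
By the previous paragraph, $gG_x$ is determined by $Y$, and it exists exactly when $Y$ has formal type $\nabla_{\gamma'}$ at $0$. The stack $[\widetilde{\C M}/G]$ is stratified by the pieces of $\C M(\gamma')$. Principal $G$-bundles on the affine line are trivial, and a regular singularity with unipotent monodromy has a unique logarithmic extension with nilpotent residue. So $[\widetilde{\C M}/G]$ classifies $G$-connections on $\mathbb G_m$ that have formal type $\nabla_{\gamma'}$ at $0$ and are regular with unipotent monodromy at $\infty$. Their automorphism groups embed in $A$. An automorphism that is trivial at $\infty$ is trivial, so $\widetilde{\C M}$ is an algebraic space.

\subsection{} Put $\Xi=\int\gamma'\,dt/t$. A Stokes direction is a value of $\arg t$ at which the leading term of some $\al(\Xi)$ is purely imaginary. On each arc between Stokes directions, the signs of the numbers $\operatorname{Re}\al(\Xi)$, for $|t|$ small, define a Weyl chamber. Let $w_1,\dots,w_m$ be the relative positions of consecutive chambers during one turn, and let $b=\sigma_{w_1}\cdots\sigma_{w_m}$. Counting the walls that are crossed, we see that $b$ has length
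\begin{equation}\label{e:length}
\ell(b)=-\sum_{\al\in\Phi}\val\al(\gamma').
\end{equation}
For small $|t|$, the straight line homotopy from $-\Xi$ to $t^{-N}\gamma$ avoids the root hyperplanes. So $\Xi$ traces the braid $\Delta^{-2N}\beta_\gamma$. The argument of every $\al(\Xi)$ decreases, so every wall is crossed in the negative sense. Hence, up to conjugation and reversal of the word,
\begin{equation}\label{e:b}
b=\Delta^{2N}\beta_\gamma^{-1}.
\end{equation}

We use the irregular Riemann--Hilbert correspondence; see \cite[Chapter IV]{Mal} and \cite{BV}, and \cite{BY} for reductive structure groups. It has two parts.
\begin{enumerate}
\item Germs of meromorphic $G$-connections with exponential factor $\Xi$ are equivalent to torsors, on the circle of directions, under the sheaf of automorphisms of $\nabla_{\gamma'}$ of moderate growth.
\item In a holomorphic family with constant formal type, the subspace of horizontal sections of moderate growth in a given direction varies holomorphically.
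\end{enumerate}
In our case, the stalk of the sheaf in (1) is a Borel subgroup on each arc. At a Stokes direction, it is the intersection of the two adjacent Borel subgroups. A torsor is therefore a $G$-local system together with Borel reductions on the arcs, in relative positions $w_1,\dots,w_m$. On an arc, the Borel subalgebra consists of the horizontal sections of moderate growth of the adjoint bundle. The formal monodromy imposes no further condition, because $1-w_\gamma$ is surjective on $H'$.

A connection $Y\in\Lambda$ with $Y(\infty)\in\C N$ has a unique fundamental solution $p(t^{-1})\,t^{Y(\infty)}$ with $p$ entire and $p(0)=1$. This solution depends holomorphically on $Y$, and it frames the local system. We obtain a holomorphic $G$-equivariant bijection
$$\mathsf{RH}:\widetilde{\C M}(\bC)\longrightarrow\C U(b)(\bC),\qquad u=\exp(2\pi i\,Y(\infty)).$$
In particular, $G$ has finite stabilizers on $\C U(b)$.

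\subsection{} Let $O\subset\C N$ be an orbit. We indicate by a subscript $O$ the parts of these spaces that lie over it.

\begin{lemma}\label{l:homeo}
The map $\mathsf{RH}:\widetilde{\C M}_O\to\C U(b)_O$ is a homeomorphism.
\end{lemma}

\begin{proof}
If we allow $u$ to be any element of $G$ in the definition of $\C U(b)$, we get a smooth variety of dimension $\dim G+\ell(b)$. Consider its projection to $G$, at a point of $\C U(b)$. For $g\in B_j$, we may replace $u$ by $gu$ and conjugate $B_j,\dots,B_m$ by $g$. We may also conjugate the whole tuple. So a vector orthogonal to the image of the differential lies in every $\operatorname{Lie}B_j$ and is fixed by $u$. It belongs to the Lie algebra of the stabilizer, and hence is zero. Thus $\C U(b)_O$ is smooth of dimension $\ell(b)+\dim O$.

Write $[~:~]$ for the relative dimension of two lattices. The stack $\Gamma_1\backslash G(F)/G_x$ is smooth of dimension $[\fg(\C O):\fg_{x,0}]$. Take a quasi-compact open substack of it, and $R$ large. Over this substack, the elements $Y\in\Lambda\cap g*\fg_{x,-R}$ form an affine bundle of rank $[\fg_{x,-R}:t\fg(\C O)]$. The condition at $0$ has codimension at most $[\fg_{x,-R}:\fg_{x,0}]-\dim S(\gamma')/\fg_{x,0}$. The condition at $\infty$ has codimension at most $\dim\fg-\dim O$. So every component of $\widetilde{\C M}_O$ has dimension at least
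$$\dim S(\gamma')/\fg_{x,0}+\dim O.$$
The tangent space of $S(\gamma')/\fg_{x,0}$ at $\gamma'$ is $[\ft^\perp_{\ge0},\gamma']/\ft^\perp_{\ge0}$. Its dimension is $-\val\det(\ad\gamma'|_{\ft^\perp})$, which is $\ell(b)$ by (\ref{e:length}).

Thus $\mathsf{RH}$ is a holomorphic bijection onto a manifold, and the source has everywhere at least the dimension of the target. By the open mapping theorem, applied on \'etale charts, it is open.
\end{proof}

Equivariant cohomology with compact supports is invariant under equivariant homeomorphisms. Summing over $O$, we get $\chi_w(\C M(\gamma'))=\chi_w([\C U(b)/G])$. Proposition \ref{p:conn} now follows from Lemma \ref{l:betti} and (\ref{e:b}).

\section{Proof of the main theorem}\label{s:proof}

\subsection{} Let $d=\dim\fg$. The polynomial $\prod_{i=0}^d(z-q^{2i})$ is monic, and its constant term is a unit of $\bZ[q^{\pm1}]$. So $z$ is invertible modulo this polynomial, and there are $C_0,\dots,C_d\in\bZ[q^{\pm1}]$ with $1\equiv z^{n/2}\sum_jC_jz^j$. It follows that every sequence of the form $a(N)=\sum_{i=0}^dc_iq^{iN}$, defined for even $N$, satisfies
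\begin{equation}\label{e:recur}
a(0)=\sum_{j=0}^dC_j(q)\,a(n+2j).
\end{equation}
By (\ref{e:twist}), this applies to $a(N)=\hh_{\Delta^{2N}\beta_\gamma^{-1}}(w)$. Proposition \ref{p:conn} then shows that $\hh_{\beta_\gamma^{-1}}(w)$ is a Laurent polynomial, and that
\begin{equation}\label{e:final}
\hh_{\beta_\gamma^{-1}}(w)\big|_{v=1}=\ep(w)\sum_jC_j(1)\,\chi_w(\C M_{n+2j}).
\end{equation}

\subsection{} Reduce $\gamma$, $\Fl_\gamma$, $S$ and the stacks $\C M_{n+2j}$, $0\le j\le d$, at a general closed point with residue field $k$. Let $f_N$ be the characteristic function of $t^{-N}S(k)$, and put
$$\mu_N=\sum_{g\in G(F)/G_x}f_N(g^{-1}\cdot X)\,dX,\qquad a(N)=|G(k)|^{-1}D_{\mu_N}(\tilde Q_w).$$
We have $\mu_N(h)=q^{Nd}\mu_0(h(t^{-N}\,\cdot))$. By (\ref{e:hom}), for even $N$ the sequence $a(N)$ is a linear combination of the sequences $q^{N(d-\dim O/2)}$. So it satisfies (\ref{e:recur}).

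The measure $\mu_0$ is supported in positive depth. Hence $a(0)=|G(k)|^{-1}\mu_0(\tilde Q_w)$, which is given by Lemma \ref{l:local}. For $N\ge n$, the function $f_N$ satisfies (\ref{e:f}). The groups $\Gamma_y$ are connected, so the count of $\C M_N$ depends on their orders but not on their actions. By (\ref{e:N}) and Theorem \ref{t:rec},
$$\#_w\C M_N(k)=\NN(f_N,Q_w)=\ep(w)q^{-l}a(N).$$
Substituting in (\ref{e:recur}), we obtain
$$q^c\sum_i(-1)^i\tr(\Fr\circ w,H^i(\Fl_\gamma)^A)=\ep(w)q^l\sum_jC_j(q)\,\#_w\C M_{n+2j}(k).$$
The same identity holds over every finite extension of $k$, so it is an identity of exponential sums. We take its value at $0$, as in section \ref{s:spread}. The left side becomes $\chi_\gamma(w)$, and the right side becomes the right side of (\ref{e:final}). This proves Theorem \ref{t:main}. \qed

\section{Elliptic fake degrees and formal degrees}\label{s:app}

\subsection{} We adopt the notation of \cite{CO}. The elliptic pairing, the elliptic fake degree and the Fourier operator are
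\begin{gather*}
\langle\chi,\chi'\rangle^\el_W=\frac1{|W|}\sum_w\chi(w)\chi'(w)\det(1-w),\\
F^W_{[\chi]}=(q-1)^l\Big\langle\chi,\frac1{\det(1-q\,\cdot)}\Big\rangle^\el_W,\qquad\EF(\delta)=\sum_{\delta'}\{\delta,\delta'\}\delta'.
\end{gather*}
Let $P_W(q)$ be the Poincar\'e polynomial and $d_\delta(q)=\rho_\delta(1)$ the generic degree. By \cite[\S5.5]{CO},
\begin{equation}\label{e:degree}
\frac{d_\delta(q)}{P_W(q)}=(1-q)^l\sum_{\delta'}\{\delta,\delta'\}\Big\langle\delta',\frac1{\det(1-q\,\cdot)}\Big\rangle_W.
\end{equation}

\begin{corollary}\label{c:ell}
For every class function $\phi$ on $W$,
$$\langle\chi_\gamma,\phi\rangle^\el_W=\EF(\phi)(w_\gamma).$$
In particular, the values of $\chi_\gamma$ on elliptic elements depend only on the type of $\gamma$, and
$$F^W_{[\chi_\gamma]}=(-1)^l\sum_\delta\delta(w_\gamma)\frac{d_\delta(q)}{P_W(q)}.$$
If $\gamma,\gamma'$ have types $w,w'$, then $\det(1-w')\chi_\gamma(w')=\det(1-w)\chi_{\gamma'}(w)$.
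\end{corollary}

\begin{proof}
Multiply $\hh_{\beta_\gamma^{-1}}(w)$ by $\det(1-qw)$ and set $v=1$. Theorem \ref{t:main} gives, for all $w\in W$,
\begin{equation}\label{e:ell}
\det(1-w)\chi_\gamma(w)=\sum_{\delta,\delta'}\{\delta,\delta'\}\,\delta(w_\gamma)\,\delta'(w).
\end{equation}
The claims follow from this, the symmetry of $\{~,~\}$, and (\ref{e:degree}).
\end{proof}

Every elliptic class is the type of some $\gamma$. So (\ref{e:ell}) describes the restriction of $\EF$ to elliptic classes without reference to families or to the finite groups attached to them.

Now let $\pi$ be a discrete series module of the Iwahori--Hecke algebra of a split, simply connected, simple $p$-adic group. Let $\lim\pi$ be its specialization to the affine Weyl group at $q=1$. For a maximal proper subset $J$ of the affine simple reflections and an elliptic $w\in W_J$, choose an element $\gamma(J,w)$ of type $w$ for the simply connected complex group with Weyl group $W_J$.

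\begin{corollary}\label{c:formal}
If an Iwahori subgroup has volume $1$, the formal degree of $\pi$ is
$$\hat\mu_\pi=\sum_{J}\frac1{|W_J|}\sum_{w\in W_J\text{ elliptic}}(\lim\pi)(w)\;F^{W_J}_{[\chi_{\gamma(J,w)}]}.$$
\end{corollary}

\begin{proof}
The formula of \cite[\S5.4]{CO} has this form, with the last factor replaced by $(-1)^l\sum_\delta\delta(w)d_\delta(q)/P_{W_J}(q)$. Apply Corollary \ref{c:ell}.
\end{proof}

\subsection{} Let $\tau$ be the canonical trace of $\C H$, defined by $\tau(T_w)=0$ for $w\ne1$ and $\tau(1)=1$.

\begin{corollary}\label{c:euler}
The Euler numbers of $\Gr_\gamma/A$ and $\Fl_\gamma/A$ are
$$\chi(\Gr_\gamma/A)=\lim_{v\to1}\frac{\tau(T_{\beta_\gamma}^{-1})}{(1-q)^l},\qquad\chi(\Fl_\gamma/A)=\lim_{v\to1}\frac{\tr(T_{\beta_\gamma}^{-1},\C H)}{(1-q)^l}.$$
The function $N\mapsto\chi(\Fl_{t^N\gamma}/A)$, $N\ge0$, is a polynomial of degree $l$. Its leading coefficient is $|W|/l!$ times the number of factorizations of $w_\gamma$ into $l$ reflections.
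\end{corollary}

\begin{proof}
For the first formula, average Theorem \ref{t:main} over $w$. Then use (\ref{e:degree}) and $\tau=\sum_\delta d_\delta\,\delta_v/P_W$. For the second, take $w=1$ and use $\langle\rho_\delta,R_1\rangle=\delta(1)$.

By (\ref{e:twist}), the numerator for $t^N\gamma$ is $\sum_\delta\delta(1)q^{-Nm_\delta}\delta_v(\beta_\gamma^{-1})$. Its coefficient of $(1-q)^l$ is a polynomial in $N$ of degree at most $l$, and the coefficient of $N^l$ is $\frac1{l!}\sum_\delta\delta(1)m_\delta^l\,\delta(w_\gamma)$. The last sum is the trace of $w_\gamma^{-1}(\sum_r(1+r))^l$ in the regular representation of $W$. It remains to note that an elliptic element is a product of $l$ reflections and of no fewer.
\end{proof}

\subsection{} Let $G$ be of type $G_2$, and let $c$ be a Coxeter element. The matrix of $\EF$ on the elliptic classes $c,c^2,c^3$ is given in \cite[\S5.8]{CO}. Inserting it in (\ref{e:ell}) gives Table \ref{t:G2}, which is valid for all $\gamma$. The rows agree with the characters of the irreducible spherical modules of the rational Cherednik algebra at the parameters $1/6$, $1/3$ and $1/2$. These modules have dimensions $1$, $4$ and $9$, and they are attached to homogeneous elements in \cite{OY}.

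\begin{table}[h]
\caption{The values $\chi_\gamma(w)$ on elliptic classes in $G_2$\label{t:G2}}
\begin{tabular}{|c|c|c|c|}
\hline
type of $\gamma$&$w=c$&$w=c^2$&$w=c^3$\\
\hline
$c$&$1$&$1$&$1$\\
\hline
$c^2$&$3$&$1$&$0$\\
\hline
$c^3$&$4$&$0$&$1$\\
\hline
\end{tabular}
\end{table}

\subsection{} We end with an element that is not homogeneous. Let $G=Sp(4)$, and let $\gamma$ have eigenvalues $\pm t^{1/2},\pm t^{3/2}$. Then $w_\gamma=-1$ and $\beta_\gamma=\sigma_{w_0}\sigma_s^2$, where $s$ is the reflection in the long simple root. Let $\epsilon$ be the nontrivial linear character of $W$ with $\epsilon(s)=1$, and let $\epsilon'=\epsilon\otimes\sgn$. The values of $\delta_v(\beta_\gamma)$ for $\delta=\triv,\epsilon,E,\epsilon',\sgn$ are
$$q^6,\qquad q^4,\qquad-q^4-q^2,\qquad q^2,\qquad1.$$
The Fourier transform turns this combination of characters into $q^6\triv-q^2\epsilon-q^4\epsilon'+\sgn$. By (\ref{e:positive}), $\chi_\gamma$ takes the values $8,4,2,2,0$ at the identity, the reflection $s$, a reflection in a short root, a Coxeter element, and $-1$. Therefore
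$$\chi_\gamma=3\,\triv+2E+\epsilon.$$

This can be confirmed by listing the self-dual lattices stable under $\gamma$. Modulo $A$, they form three affine cells, of dimensions $0,1,2$. The reduction of $\gamma$ on these cells has Jordan type $(2,1,1)$, $(2,2)$ and $(4)$, respectively. Their contributions to the stable part are $\triv+E+\epsilon$, $\triv+E$ and $\triv$.

\end{document}
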